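\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks
\title{Uniqueness and non-uniqueness of the solutions to the Muskat equation with turnover points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Muskat problem for two fluids of equal viscosity, with no sign condition on the Rayleigh--Taylor coefficient. We prove that a smooth solution is determined by its interface at a single time, whatever the number and the degeneracy of its turnover points. Some smoothness is necessary. For every $\theta<1$ there is an analytic curve from which infinitely many $C^{1,\theta}$ solutions start, although the solution from the same curve is unique in every H\"older class above $C^2$. Among Lipschitz curves, uniqueness fails for every analytic initial curve with a turnover point, and even for every sufficiently steep analytic graph in the stable regime.
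\end{abstract}

\tableofcontents

\section{Introduction}
The Muskat problem describes two immiscible fluids moving through a porous medium under gravity. When the viscosities agree and the physical constants are set to one, the density $\rho$, the velocity $v$ and the pressure satisfy
\begin{equation}\label{ipm}
\pa_t\rho+v\cdot\nabla\rho=0,\qquad v=-\nabla p-(0,\rho),\qquad \nabla\cdot v=0 .
\end{equation}
The density equals $\rho_1$ in an upper domain $D_1(t)$ and $\rho_2\ne\rho_1$ in a lower domain $D_2(t)$. We work in the periodic setting. The interface $\Gamma(t)$ is parametrized by $f=f_1+if_2$, with $f(\al+2\pi,t)=f(\al,t)+2\pi$. We rescale time, reversing it if $\rho_2<\rho_1$. Then the interface obeys (see \cite{CCFGL})
\begin{equation}\label{muskat}
\pa_t f(\al)=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{\sin(f_1(\al)-f_1(\beta))\,(\pa_\al f(\al)-\pa_\al f(\beta))}{\cosh(f_2(\al)-f_2(\beta))-\cos(f_1(\al)-f_1(\beta))}\,d\beta .
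\end{equation}
Only the normal component of \eqref{muskat} is dictated by \eqref{ipm}. Accordingly, we call $f$ a \emph{solution} if \eqref{muskat} holds up to a real multiple of $\pa_\al f$, and if at each time $f$ satisfies the arc-chord condition $|f(\al)-f(\beta)|\ge c|\al-\beta|$.

The Rayleigh--Taylor coefficient is
\[
\sigma=\frac{\pa_\al f_1}{|\pa_\al f|^2}.
\]
The equation is forward parabolic where $\sigma>0$ and backward parabolic where $\sigma<0$. The zeros of $\sigma$ are the \emph{turnover points}. We call a turnover point \emph{simple} if $\pa_\al^2f_1\ne0$ there.

Once $\sigma$ changes sign, the problem is ill-posed in both directions of time. Analytic curves still give rise to analytic solutions for a short time \cite[Theorem 5.1]{CCFGL}. Shi \cite{Shi1,Shi2} asked in which class solutions are unique in this regime. As a step towards an answer, Shi proved that smooth solutions are analytic away from the turnover points and, under non-degeneracy assumptions, in a complex region that closes up quadratically at those points.

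Our first theorem answers the question for all smooth solutions.

\begin{theorem}\label{thmU}
Let $I$ be an interval and let $f,\tilde f\in C^\infty(\R\times I)$ be solutions. If $\Gamma(t_0)=\tilde\Gamma(t_0)$ for one $t_0\in I$, which may be an endpoint, then $\Gamma(t)=\tilde\Gamma(t)$ for all $t\in I$.
\end{theorem}

Nothing is assumed about $\sigma$. There may be infinitely many turnover points, they may be created or merge, and the interface may contain vertical segments. When the turnover points are simple, a few derivatives suffice.

\begin{theorem}\label{thmF}
Let $f,\tilde f$ be solutions on $[0,T_0]$ with the same initial interface, all of whose turnover points are simple. Then $\Gamma(t)=\tilde\Gamma(t)$ for small $t$ in each of the following cases:
\begin{itemize}
\item[(a)] $f,\tilde f\in C^1([0,T_0],C^6)$;
\item[(b)] $\Gamma(0)$ is analytic and $f,\tilde f\in C([0,T_0],C^{2,\theta})\cap C^1([0,T_0],C^1)$ for some $0<\theta<1$.
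\end{itemize}
\end{theorem}

Below two derivatives uniqueness fails. By a \emph{particle} we mean a point of $\Gamma(t)$ that moves with the mean of the velocities of the two fluids.

\begin{theorem}\label{thmN}
There is an absolute constant $\nu_*>0$ with the following property. Let $f^0$ be the analytic solution starting from an analytic curve. Suppose that along some particle
\begin{equation}\label{order}
\frac{\pa_\al f^0_1}{|\pa_\al f^0|}=\nu t^k+O(t^{k+1}),
\end{equation}
where either $k\ge1$ is an integer and $\nu>0$, or $k=0$ and $0<\nu\le\nu_*$. Then for some $T>0$ there are uncountably many solutions $f$ on $(0,T]$, with pairwise different interfaces at time $T$, such that
\begin{equation}\label{size}
\|\pa_\al^j(f-f^0)(\cdot,t)\|_{L^\infty}\le Ct^{2k+1-j(k+1)},\qquad j=0,1,2 .
\end{equation}
They are Lipschitz on $\R\times[0,T]$ and satisfy the arc-chord condition uniformly. For every $t>0$ they are analytic in $\al$, and $\sigma(\cdot,t)$ changes sign. If $k\ge1$, they are $C^1$ solutions on $\R\times[0,T]$ and belong to $C([0,T],C^{1,\theta})$ for all $\theta<\frac k{k+1}$.
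\end{theorem}

\begin{theorem}\label{thmE}
For every $k\ge1$ there is an analytic curve with only simple turnover points for which \eqref{order} holds with $\nu>0$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] For every $\theta<1$ there is an analytic initial curve for which local uniqueness fails in $C^{1,\theta}$ and holds in $C^{2,\theta'}$ for every $\theta'>0$, in the sense of Theorem~\ref{thmF}(b).
\item[(ii)] Infinitely many Lipschitz solutions, analytic for $t>0$, start from every analytic curve with a turnover point. The same is true for every analytic graph in the stable regime whose slope exceeds $1/\nu_*$ in absolute value somewhere.
\end{itemize}
\end{corollary}

Part (i) combines Theorems \ref{thmF}--\ref{thmE}. Part (ii) is the case $k=0$ of Theorem~\ref{thmN}. Indeed, $\pa_\al f_1$ has positive mean, so it takes arbitrarily small positive values as soon as it has a zero.

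\begin{rem}
At a simple turnover point, the coefficient of $t$ in \eqref{order} is a nonzero multiple of the quantity assumed not to vanish in \cite[Theorem 1.2]{Shi2}. Thus the case $k=1$ is an open condition.
\end{rem}

\begin{rem}
The solutions in Corollary~\ref{cor}(ii) overturn instantly, so there is no conflict with the uniqueness theorems for graphs. All our uniqueness statements concern the interface, that is, the solution of \eqref{ipm}, and not its parametrization. We leave open the borderline class $C^2$, and the case of finite regularity with turnover points that are not simple.
\end{rem}

\subsection{Background}
For graphs in the stable regime, local well-posedness was proved in \cite{CG} and now reaches the critical regularity; see for instance \cite{Ma,AN,CNX,Bes}. In that theory the classes $C^{1,\theta}$ are subcritical. Graphs with the heavier fluid on top are ill-posed in Sobolev spaces \cite{CG}.

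Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} showed that a stable graph can turn over. Afterwards the solution may lose smoothness \cite{CCFG} or become a graph again \cite{CGZ}. These solutions are constructed, and are unique, in the analytic class. By Theorem~\ref{thmU} they have no other smooth continuation past the turnover. The closest earlier works on non-analytic solutions are \cite{Shi1,Shi2}.

Weak solutions of \eqref{ipm} are not unique. Convex integration produces solutions in which the interface opens into a mixing zone \cite{Sz,CCF,FS,CFM}, also from some stable data; see \cite{LM} for different viscosities. These solutions do not satisfy \eqref{muskat}. To our knowledge, Theorem~\ref{thmN} is the first example of non-uniqueness in which the interface stays sharp.

For scalar analytic first order equations, uniqueness without hyperbolicity is due to Baouendi, Goulaouic and Treves \cite{BGT} and to M\'etivier \cite{Me1}. It can fail for analytic systems \cite{Me2}. It can also fail for linear vector fields $\pa_t+a(x,t)\pa_x$ with a smooth complex coefficient, by an example of Cohen \cite[Section 13.6]{Ho}. Since \eqref{muskat} resembles a nonlocally coupled pair of such vector fields, Theorem~\ref{thmU} has to use its particular structure.

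\subsection{The outline of the proofs}
We lift the interface to the curve $\g=(f,\bar f)$ in $\C^2$. Up to a complex multiple of its tangent, $\g$ moves with a vector field $V$ that is holomorphic in $\{(z,w):z\in D_1,\ \bar w\in D_2\}$ and preserves $dz\wedge dw$. For analytic curves this is a form of the Schwarz function method used to find exact two-phase flows \cite{Cr,ASN}. It is also related to the motion of complex singularities in Hele-Shaw flow \cite{Ta}.

Trajectories of $V$ leave $\g$ where $\sigma>0$ and arrive at $\g$ where $\sigma<0$. The main step is to show that the two families match: a trajectory that leaves $\g$ and is driven back lands exactly on $\g$. This is a nonlinear analogue of the constancy on fibres of Baouendi and Treves \cite{BT}. We prove it by unique continuation and induction on the number of zeros of $\sigma$ along the trajectory. Finiteness of this number, for a dense set of trajectories, comes from a positivity property of the Muskat kernel which prevents $\sigma$ from vanishing to infinite order.

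The matching lets us compute the velocities of two solutions from a single surface in $\C^2$, transported by their two flows. We build this surface by a pseudoanalytic extension, in the sense of \cite{Dy}. The resulting Lagrangian system loses no derivative, and Gronwall's inequality applies.

For non-uniqueness, the model for a small perturbation $h$ of an almost vertical interface is
\begin{equation}\label{model}
\pa_th=-\nu t^k(-\Delta)^{1/2}h-\frac1{2\pi}\pa_\al\int\frac{(h(\al)-h(\beta))^2}{(\al-\beta)^2}\,d\beta .
\end{equation}
It has an explicit self-similar solution with zero initial data, whose complex singularities are two double poles at distance of order $t^{k+1}$ from the real axis. We continue it to an exact solution by a fixed point argument. As in \cite{JS,ABC}, unstable modes in similarity variables then give further solutions. Our norms are of the type used by Duchon and Robert \cite{DR}.

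\subsection{Organization of the paper}
Section~\ref{sec3} derives the equation in $\C^2$, and Section~\ref{sec4} studies the zeros of $\sigma$. Theorems \ref{thmU} and \ref{thmF} are proved in Section~\ref{sec5}, Theorem~\ref{thmN} in Section~\ref{sec6}, and Theorem~\ref{thmE} in Section~\ref{sec7}. The Appendix contains a unique continuation lemma.

\section{Notation}
Functions on $\C$ are $2\pi$-periodic. Functions and forms on $\C^2$ are invariant under $(z,w)\mapsto(z+2\pi,w+2\pi)$. Integrals over curves and surfaces are taken over one period.

\medskip
\noindent $K(z)=\frac12\cot\frac z2$: the periodic Cauchy kernel.

\smallskip
\noindent $\|z\|$: the distance from $z\in\C$ to $2\pi\mathbb Z$.

\smallskip
\noindent $F^*(z)=\overline{F(\bar z)}$: the reflection of a holomorphic function.

\smallskip
\noindent $[X,Y]=X_1Y_2-X_2Y_1$ for $X,Y\in\C^2$.

\smallskip
\noindent $\g=(f,\bar f)$, and $\Omega(t)=\{(z,w)\in\C^2: z\in D_1(t),\ \bar w\in D_2(t)\}$.

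\section{The equation in $\C^2$}\label{sec3}
The kernel in \eqref{muskat} equals $K(z)+K(\bar z)$ with $z=f(\al)-f(\beta)$. The integral $\int K(f(\beta)-z)\,df(\beta)$ equals $\pi i$ for $z\in D_1$ and $-\pi i$ for $z\in D_2$, so its principal value on $\Gamma$ vanishes. Hence $f$ is a solution if and only if, for some real function $\lambda$,
\begin{equation}\label{equ}
\pa_tf=u+\lambda\,\pa_\al f,\qquad \bar u(\al)=\frac1{2\pi}\,p.v.\!\int K(f(\beta)-f(\al))\,d\bar f(\beta).
\end{equation}
Here $u$ is the Birkhoff--Rott velocity, that is, the velocity of the particles. For $z\notin\Gamma(t)$ and $(z,w)\in\Omega(t)$ respectively, define
\begin{equation}\label{defV}
U(z,t)=\frac1{2\pi}\int K(f(\beta)-z)\,d\bar f(\beta),\qquad V(z,w,t)=\Big(\frac i2+\overline{U(\bar w,t)},\ \frac i2+U(z,t)\Big).
\end{equation}
By the Plemelj--Privalov theorem, $U$ is $C^{n,\theta}$ up to the boundary on each side when $f\in C^{n+1,\theta}$. If $f$ is smooth in $(\al,t)$, then $U$ is smooth in $(z,t)$ up to the boundary, since integration by parts writes each derivative as a Cauchy integral with a smooth density.

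\begin{lemma}\label{lemV}
The field $V$ is holomorphic in $\Omega(t)$, with $\pa_zV_1+\pa_wV_2=0$. On the curve,
\begin{equation}\label{trace}
V(\g)=(u,\bar u)+i\sigma\,\pa_\al\g .
\end{equation}
In particular \eqref{equ} is equivalent to $[\pa_t\g-V(\g),\pa_\al\g]=0$.
\end{lemma}

\begin{proof}
The first assertion is clear. The limits of $U$ from $D_1$ and $D_2$ are $\bar u\pm\frac i2\pa_\al\bar f/\pa_\al f$. Since $2\sigma=1/\pa_\al f+1/\pa_\al\bar f$, this gives \eqref{trace}. By \eqref{trace} the bracket equals $2i\Im((\pa_tf-u)\pa_\al\bar f)$.
\end{proof}

\section{The zeros of the Rayleigh--Taylor coefficient}\label{sec4}

\begin{lemma}\label{lemflat}
For a $C^\infty$ solution, $\sigma(\al,t)$ has no zero of infinite order.
\end{lemma}

\begin{proof}
Fix $t$, and let $U$ denote the restriction of \eqref{defV} to $\overline{D_1}$. By \eqref{equ} and \eqref{trace},
\[
\Re U(f(\al))=\pa_tf_1-\lambda\pa_\al f_1+\sigma\pa_\al f_2 .
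\]
Let $Z$ be the closed set of $\al$ at which both $\pa_\al f_1$ and $\pa_\al\Re U(f(\al))$ vanish to infinite order in $\al$. If $\sigma$ vanishes to infinite order at $(\al,t)$, then $\al\in Z$. We show that $Z$ is open. Since $f_1$ is not constant, it follows that $Z$ is empty.

Take a point of $Z$ and translate it to the origin. Near it the curve is $\{\phi(y)+iy:|y|\le r\}$, where $\phi$ vanishes to infinite order at $0$. Let $\sum c_nz^n$ be the Taylor series of $U$ at $0$. Then $U(\phi(y)+iy)$ has Taylor series $\sum c_ni^ny^n$, so
\begin{equation}\label{cn}
\Re(i^nc_n)=0,\qquad n\ge1 .
\end{equation}
Write $d\bar f=df-2i\,df_2$ in \eqref{defV}. The term with $df$ is constant. Moreover $\int_{-r}^r(iy-z)^{-1}dy$ continues holomorphically across $0$ from either half-plane. So for small real $z\in D_1$,
\[
U(z)=\pm\frac i\pi\int_{-r}^r\Big(\frac1{\phi(y)+iy-z}-\frac1{iy-z}\Big)dy+U_0(z),
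\]
with $U_0$ holomorphic near $0$. We differentiate $n-1$ times and let $z\to0$. This is allowed because $|(\phi+iy-z)^{-n}-(iy-z)^{-n}|\le n|\phi||y|^{-n-1}$. We obtain
\[
i^{n-1}c_{n-1}=\pm\frac1\pi\int_{-r}^r\big((y-i\phi)^{-n}-y^{-n}\big)\,dy+O(C^n),
\]
with $C$ independent of $n$. For even $n\ge2$ the real part of the integrand has a sign:
\[
y^{-n}-\Re(y-i\phi)^{-n}\ \ge\ y^{-n}-(y^2+\phi^2)^{-n/2}\ \ge\ y^{-n}\frac{\phi^2}{y^2+\phi^2}.
\]
Thus \eqref{cn} gives $\int_{-r}^ry^{-n}\phi^2(y^2+\phi^2)^{-1}dy=O(C^n)$ for all even $n$. This forces $\phi=0$ near $0$. Then $U$ continues holomorphically across the segment, and by \eqref{cn} its real part is constant there. Hence $Z$ is open.
\end{proof}

Given a function $\sigma(x,t)$ on $\R\times[0,T]$, we call an open interval $I$ \emph{regular} if the zero set of $\sigma$ in $I\times[0,T]$ consists of finitely many continuous graphs $t_1(x)<\dots<t_n(x)$. We allow $n=0$.

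\begin{lemma}\label{lemreg}
Suppose that $\sigma$ is smooth and has no zero of infinite order, or that $\sigma\in C^1$ and $\pa_x\sigma\ne0$ at its zeros. Then the union of the regular intervals is dense in $\R$.
\end{lemma}

\begin{proof}
In the second case the zero set is locally a $C^1$ graph $x=\xi(t)$. By Sard's theorem, for almost every $x$ the zeros of $\sigma(x,\cdot)$ are simple and lie in $(0,T)$. The implicit function theorem then applies.

In the first case let $E$ be the closed set where $\pa_t^j\sigma=0$ for all $j\ge0$. At a point of $E$, take the least $l$ such that $\pa_x^l\pa_t^j\sigma\ne0$ for some $j$. Then $l\ge1$, and $F=\pa_x^{l-1}\pa_t^j\sigma$ satisfies $F=\pa_tF=0\ne\pa_xF$ at that point. The set $\{F=0\ne\pa_xF\}$ is a countable union of smooth graphs $x=\xi(t)$, and our $x$ is a critical value of one of them. So the projection of $E$ to the $x$-axis is a closed null set.

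Off this set, $\sigma(x,\cdot)$ has finitely many zeros counted with multiplicity. By Rolle's theorem their number is upper semicontinuous in $x$. Every interval therefore contains a subinterval on which it is constant, namely one around a point where it is minimal. There the total multiplicity near each zero is preserved, so the number of distinct zeros is bounded and lower semicontinuous. Near a point where this number is maximal it is constant, and the zeros depend continuously on $x$.
\end{proof}

\section{Uniqueness}\label{sec5}
Until Section~\ref{sec55} the solutions are smooth. The set of times at which two interfaces agree is closed. It is therefore enough to take $t_0=0$ and prove agreement on $[0,T]$ for some $T>0$; the proof on $[-T,0]$ is identical. After a time-independent reparametrization, $f(\cdot,0)=\tilde f(\cdot,0)$. In this section $\ep$ denotes a quantity that tends to $0$ with $T$. The constants $c,C$ depend on the solutions but not on $T$.

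\subsection{Lagrangian coordinates}
Extend $V_1(w,t)$ and $V_2(z,t)$ to smooth periodic functions on $\C$ with bounded derivatives. Let $X_t$ be the flow of the extended field, and set $\omega_t=X_t^*(dz\wedge dw)$. Then $|DX_t-\mathrm{Id}|\le\ep$. On $\overline{\Omega(t)}$ the matrix $DV$ is complex linear with zero trace. Hence, for $a\in\C^2$,
\begin{equation}\label{conserve}
\text{$\omega_t(a)$ is constant on any time interval on which $X_t(a)\in\overline{\Omega(t)}$.}
\end{equation}

Near the initial curve we use the coordinates $(x,y,\zeta)\in\R\times\R\times\C$ given by
\[
(z,w)=\g(x,0)+iy\,\pa_x\g(x,0)+(0,\zeta).
\]
Thus $(x,y)$ are tubular coordinates for $z$ around $\Gamma(0)$. Let $\mathbf c=X_t^{-1}(\g(\al,t))$. By \eqref{equ} and \eqref{trace},
\begin{equation}\label{dc}
DX_t\,\pa_\al\mathbf c=\pa_\al\g,\qquad DX_t(\pa_t\mathbf c-\lambda\pa_\al\mathbf c)=-i\sigma\,\pa_\al\g .
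\end{equation}
In coordinates this gives $\pa_\al\mathbf c=(1,0,0)+O(\ep)$ and $\pa_t\mathbf c-\lambda\pa_\al\mathbf c=-\sigma\,((0,1,0)+O(\ep))$. So we can use $x$ as the parameter in place of $\al$, and write
\begin{equation}\label{gp}
\mathbf c(x,t)=(x,g(x,t),p(x,t)),\qquad |g_x|+|p_x|\le\ep,\quad g_t=-\sigma(1+O(\ep)),\quad |p_t|\le\ep|g_t| .
\end{equation}
At $t=0$ we have $g=p=0$. Both vectors in \eqref{dc} are complex multiples of $\pa_\al\g$, so
\begin{equation}\label{null}
\omega_t(\pa_x\mathbf c,\pa_t\mathbf c)=0 .
\end{equation}
From now on we regard $\sigma$ as a function of $(x,t)$. By Lemmas \ref{lemflat} and \ref{lemreg}, the regular intervals are dense.

\begin{lemma}\label{lemcone}
There is $r_1>0$, independent of small $T$, with the following property. If $a=(x,y,\zeta)$ satisfies $g(x,t)\le y\le r_1$ and $|\zeta-p(x,t)|\le r_1(y-g(x,t))$, then $(z,w)=X_t(a)$ lies in $\overline{\Omega(t)}$. Moreover, $z$ and $\bar w$ are at distance at least $c(y-g(x,t))$ from $\Gamma(t)$.
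\end{lemma}

\begin{proof}
We have $X_t(a)-X_t(\mathbf c(x,t))=(y-g)(i\pa_\al\g+O(r_1+\ep))$. So $z$ and $\bar w$ are displaced from the same point of $\Gamma(t)$, in directions close to $i\pa_\al f$ and $-i\pa_\al f$ respectively.
\end{proof}

\subsection{Returning trajectories}
By \eqref{gp}, the change of $p$ is bounded by the total variation of $g$. The next lemma says that the contributions of the excursions of $g$ cancel exactly. It is expressed through the pseudo-distance commonly used to code a tree by a height function (see e.g.\ \cite{HL}):
\[
d_x(s,t)=2\max_{[s,t]}g(x,\cdot)-g(x,s)-g(x,t).
\]
Here and below, $[s,t]$ is the interval between $s$ and $t$, in either order.

\begin{lemma}\label{lemtree}
For all $x$ and all $s,t\in[0,T]$,
\begin{equation}\label{tree}
|p(x,s)-p(x,t)|\le\ep\,d_x(s,t).
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous in $x$, so we may assume that $x$ lies in a regular interval $I$. Put $t_0=0$ and $t_{n+1}=T$. Then $g(x,\cdot)$ is strictly monotone on each branch $[t_l,t_{l+1}]$. For $j\le j'$ we prove the following statement by induction on $j'-j$.
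\begin{center}
$(H_{j,j'})$\quad If $x\in I$, $s\in[t_j,t_{j+1}]$, $t\in[t_{j'},t_{j'+1}]$ and $d_x(s,t)=0$, then $p(x,s)=p(x,t)$.
\end{center}

First observe that if this holds for all pairs among some consecutive branches, then \eqref{tree} holds on their union. Indeed, let $s<t$ and let $s'$ be a maximum point of $g(x,\cdot)$ on $[s,t]$. On $[s,s']$, the function $g$ lies below its running maximum on finitely many intervals, and $p$ has zero increment over each of them. On the rest of $[s,s']$, $g$ increases. So $|p(x,s')-p(x,s)|\le\ep(g(x,s')-g(x,s))$ by \eqref{gp}. The same argument applies on $[s',t]$, starting from $t$.

The statement $(H_{j,j})$ is trivial. Let $j<j'$ and set
\[
y_-(x)=\max_{j<l\le j'}g(x,t_l(x)),\qquad y_+(x)=\min\{g(x,t_j(x)),\,g(x,t_{j'+1}(x))\}.
\]
If $d_x(s,t)=0$, then $y=g(x,s)=g(x,t)$ lies in $[y_-,y_+]$. Suppose first that $y=y_-=g(x,t_l)$. Then $(H_{j,l-1})$ and $(H_{l,j'})$ give $p(x,s)=p(x,t_l)=p(x,t)$.

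It remains to consider a component $I'$ of $\{y_-<y_+\}$ and the region
\[
O=\{x\in I',\ y_-(x)<y<y_+(x)\}.
\]
For $(x,y)\in O$, let $s$ and $t$ be the times in the two branches at which $g=y$. The points $a=\mathbf c(x,s)$ and $a'=\mathbf c(x,t)$ describe two $C^1$ graphs $w=S(z)$ and $w=\hat S(z)$ over $O$. By \eqref{gp} their gradients are bounded. They extend continuously to $y=y_\pm$, and we have just seen that $\Delta=S-\hat S$ vanishes on $y=y_-$.

Let $\tau=t_{j'}(x)$. By the induction hypothesis, \eqref{tree} holds on $[t_j,\tau]$ and on $[\tau,t_{j'+1}]$. So $|p(x,s)-p(x,s')|\le\ep(y-g(x,s'))$ for $s'\in[s,\tau]$, and Lemma~\ref{lemcone} gives $X_{s'}(a)\in\overline{\Omega(s')}$. By \eqref{conserve} and \eqref{null}, $\omega_\tau(a)$ vanishes on the tangent plane of the first graph. In the same way, $\omega_\tau(a')$ vanishes on the tangent plane of the second.

On a graph $w=S(z)$ we have $dz\wedge dw=S_{\bar z}\,dz\wedge d\bar z$. Thus $S_{\bar z}$ equals a quadratic polynomial in $\nabla S$ whose coefficients are linear in those of $\omega_\tau(a)-dz\wedge dw$, and these are $O(\ep)$. Subtracting the corresponding identity for $\hat S$, we get
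\begin{equation}\label{belt}
|\Delta_{\bar z}|\le C\ep|\Delta_z|+C|DX_\tau(a)-DX_\tau(a')|\le C\ep|\Delta_z|+C|\Delta| .
\end{equation}
Extend $\Delta$ by zero to $y<y_-$. The extension is locally Lipschitz and satisfies \eqref{belt} almost everywhere. By Lemma~\ref{lemuc}, $\Delta=0$. This proves $(H_{j,j'})$.
\end{proof}

\subsection{A common surface for two solutions}
Let $M(x)=\max_{[0,T]}g(x,\cdot)$. Fix $t$. For $g(x,t)\le y\le M(x)$, choose a time $s$ such that
\begin{equation}\label{adm}
g(x,s)=y,\qquad g(x,\cdot)\le y\ \text{ on }[s,t],
\end{equation}
and set $\mathbf C_t(x,y)=\mathbf c(x,s)$.

\begin{lemma}\label{lemsheet}
The map $\mathbf C_t$ is well defined and Lipschitz. It equals $\mathbf c(x,t)$ for $y=g(x,t)$, and it is independent of $t$ for $y=M(x)$. Moreover, $X_t\circ\mathbf C_t$ takes values in $\overline{\Omega(t)}$, and $\mathbf C_t^*\omega_t=0$ almost everywhere.
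\end{lemma}

\begin{proof}
Let $s$ and $s'$ be chosen for $(x,y)$ and $(x',y')$. On $[s,s']$ we have $g(x,\cdot)\le\max(y,y')+\ep|x-x'|$. Hence $d_x(s,s')\le|y-y'|+3\ep|x-x'|$, and Lemma~\ref{lemtree} gives
\[
|p(x,s)-p(x',s')|\le\ep(|y-y'|+2|x-x'|).
\]
This proves the first assertion. For $y=g(x,t)$ we may take $s=t$. For $y=M(x)$ any maximizing time satisfies \eqref{adm}, whatever $t$ is.

By \eqref{tree} and Lemma~\ref{lemcone}, $X_{s'}(\mathbf c(x,s))\in\overline{\Omega(s')}$ for all $s'\in[s,t]$. For almost every $(x,y)$, the number $y$ is a regular value of $g(x,\cdot)$ lying strictly between $g(x,t)$ and $M(x)$. For such a point, choose a side of $t$ on which $g(x,\cdot)$ exceeds $y$, and take the closest time $s$ on that side with $g(x,s)=y$. The implicit function theorem continues $s$ to nearby points, preserving \eqref{adm}. So the tangent plane of $\mathbf C_t$ is spanned by $\pa_x\mathbf c(x,s)$ and $\pa_t\mathbf c(x,s)$. By \eqref{conserve} and \eqref{null}, $\omega_t$ vanishes on it.
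\end{proof}

For $t=0$, the lemma says that $\mathbf C_0$ is a graph $w=S(z)$ over $\{0\le y\le M(x)\}$. The function $S$ is holomorphic in the interior and equals $\bar z$ on $\Gamma(0)$. The second solution gives $\tilde M$ and $\tilde S$. Each component of $\{0<y<\min(M,\tilde M)\}$ borders an arc of $\Gamma(0)$, so $S=\tilde S$ on it. We obtain a single function $S$ on
\[
B=\{0\le y\le N(x)\},\qquad N=\max(M,\tilde M).
\]

\begin{lemma}\label{lemext}
The function $S$ extends to a periodic function whose $C^3$ norm near $\Gamma(0)$ is bounded independently of $T$, apart from the linear term $\bar z$. The extension satisfies $|S_{\bar z}|\le C(y-N(x))^2$ for $y\ge N(x)$, and $S_{\bar z}=0$ on $B$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be a regular point as in the last proof, with time $s$. For $x'$ near $x$, the point $\mathbf c(x',s)=(Z,W)$ lies on the graph of $S$. Hence $S^{(j)}(Z)=(Z_x^{-1}\pa_x)^jW$. It follows that $|S^{(j)}|\le C$ for $1\le j\le4$ in the interior of $B$.

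For $j\le3$ define $S_j$ on $B$ as follows. In the interior it is $S^{(j)}$, on the upper boundary it is the limit of $S^{(j)}$ from below, and on $\Gamma(0)$ it is $(f_x^{-1}\pa_x)^j\bar f$. Where $N>0$, the last expression is also the limit of $S^{(j)}$, because $S=\bar z$ on $\Gamma(0)$.

Join two points $(x,y)$, $(x',y')$ of $B$ by descending to the level $\min(y,y',\min_{[x,x']}N)$, moving along it, and ascending. Since $N$ is Lipschitz, the length of this path is comparable to the distance between the points. Along the path, $dS_j=S_{j+1}dz$ for $j\le2$, and $S_3$ is Lipschitz. Therefore
\[
\Big|S_j(z')-\sum_{l\le3-j}S_{j+l}(z)\frac{(z'-z)^l}{l!}\Big|\le C|z'-z|^{4-j},\qquad z,z'\in B .
\]
Whitney's theorem \cite[Chapter VI]{St}, applied to $S-\bar z$ on the cylinder, gives a $C^{3,1}$ extension with these jets and with controlled norm. The jets are holomorphic, so $S_{\bar z}$ and $\nabla S_{\bar z}$ vanish on $B$.
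\end{proof}

In our coordinates the graph $w=S(z)$ is $\zeta=P(x,y)$, and $P=\nabla P=0$ on $y=0$. Fix $r\le r_1$, independent of $T$, such that $|\nabla P|\le r_1$ for $0\le y\le r$. Take $T$ so small that $N<r/2$. Let $\Sigma$ be the part of the graph where $N(x)<y\le r$, oriented by $dx\wedge dy$, and let $\Lambda$ be its upper boundary. These objects are the same for both solutions.

\begin{lemma}\label{lemrep}
For $a=(x,y,P)\in\Sigma$ the point $(z,w)=X_t(a)$ lies in $\Omega(t)$, and $z$ and $\bar w$ are at distance at least $c(y-N(x))$ from $\Gamma(t)$. If $\eta$ is a one-form holomorphic near $\overline{\Omega(t)}$ and $d\eta=\varphi\,dz\wedge dw$, then
\begin{equation}\label{rep}
\int_{\g(\cdot,t)}\eta=\int_{X_t(\Lambda)}\eta+\int_\Sigma(\varphi\circ X_t)\,dz\wedge dw .
\end{equation}
The same holds for the second solution.
\end{lemma}

\begin{proof}
For $M(x)\le y\le r$, Lemma~\ref{lemtree} gives $|P(x,y)-p(x,t)|\le r_1(y-M)+\ep(M-g(x,t))$. So Lemma~\ref{lemcone} applies at all times. This gives the first assertion, and by \eqref{conserve} it gives $\omega_t=dz\wedge dw$ on this part of the graph. Attach this part to $\mathbf C_t$ along $y=M(x)$ and apply $X_t$. The result is a Lipschitz surface in $\overline{\Omega(t)}$ with boundary $\g(\cdot,t)-X_t(\Lambda)$. Now use Stokes' theorem. The piece coming from $\mathbf C_t$ contributes nothing by Lemma~\ref{lemsheet}. The piece $M\le y\le N$ contributes nothing because $S_{\bar z}=0$ there.
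\end{proof}

\subsection{Proof of Theorem \ref{thmU}}
Let $\delta(t)=\sup_\Sigma|X_t-\tilde X_t|$. Take $a\in\Sigma$, and write $X_t(a)=(z,w)$ and $\tilde X_t(a)=(\tilde z,\tilde w)$. By \eqref{defV}, the components of $V(z,w,t)-(\frac i2,\frac i2)$ are the complex conjugates of
\[
\frac1{2\pi}\int_\g K(z'-\bar w)\,dw'\qquad\text{and}\qquad\frac1{2\pi}\int_\g K(w'-\bar z)\,dz' .
\]
Both forms are holomorphic in $(z',w')$ near $\overline{\Omega(t)}$, so \eqref{rep} applies. We compare the first integral for the two solutions; the second is treated in the same way. Let $(z',w')$ and $(\tilde z',\tilde w')$ denote the two images of the point of integration.

On $\Lambda$ the arguments of $K$ stay away from its poles. After an integration by parts, the difference of the integrals over $\Lambda$ is
\[
\int_\Lambda\big(K(z'-\bar w)-K(\tilde z'-\bar{\tilde w})\big)\,dw'-\int_\Lambda(w'-\tilde w')\,dK(\tilde z'-\bar{\tilde w})=O(\delta(t)).
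\]
On $\Sigma$ we have
\[
|K'(z'-\bar w)-K'(\tilde z'-\bar{\tilde w})|\le C\delta(t)\big(\|z'-\bar w\|^{-3}+\|\tilde z'-\bar{\tilde w}\|^{-3}\big).
\]
The curve $\Gamma(t)$ separates $z'$ from $\bar w$, so $\|z'-\bar w\|\ge c(y-N(x))$, where $(x,y)$ is the point of integration. The same holds with tildes. By Lemma~\ref{lemext}, the difference of the integrals over $\Sigma$ is at most
\[
C\delta(t)\iint\big(\|z'-\bar w\|^{-1}+\|\tilde z'-\bar{\tilde w}\|^{-1}\big)\,dx\,dy\le C\delta(t).
\]
In the last step we used that $(x,y)\mapsto z'$ and $(x,y)\mapsto\tilde z'$ are bi-Lipschitz. Hence $\delta(t)\le C\int_0^t\delta$, and $\delta=0$.

By \eqref{rep}, $\int_\g\eta=\int_{\tilde\g}\eta$ for every entire periodic one-form $\eta$. Take
\[
\eta=\exp\Big(in\frac{z+w}2+i\xi\frac{z-w}{2i}\Big)dz,\qquad n\in\mathbb Z,\ \xi\in\R .
\]
This shows that the measures $dz$ on $\Gamma(t)$ and on $\tilde\Gamma(t)$ have the same Fourier transform on the cylinder. So they have the same support. \qed

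\subsection{Proof of Theorem \ref{thmF}}\label{sec55}
In both cases $\sigma\in C^1$, and $\pa_x\sigma\ne0$ at its zeros if $T$ is small. The second alternative of Lemma~\ref{lemreg} therefore replaces Lemma~\ref{lemflat}. In case (a), $V$ has an extension with four bounded space derivatives, continuous in time. Nothing more was used above.

In case (b), reparametrize so that $f(\cdot,0)$ is analytic. Lemma~\ref{lemext} is then immediate, since $S$ agrees on $B$ with the Schwarz function of $\Gamma(0)$. The other steps use only that the flow is $C^1$, except for the second inequality in \eqref{belt}. We now give a substitute for it.

On each side $U\in C^{1,\theta}$, so $|U''|\le C\dist(\cdot,\Gamma(t))^{\theta-1}$ by Cauchy's estimate. In tubular coordinates $\Gamma(t)$ is a $C^{2,\theta}$ graph. Let $y'$ be the height above this graph, and extend each component $F$ of $V$ by $F(x,-y')=3F(x,y')-2F(x,2y')$, followed by a cutoff. The extension is $C^{1,\theta}$, and its second derivatives obey the same bound on both sides. Consequently
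\[
|DV(\mathbf z,t)-DV(\mathbf z',t)|\le C\phi_t(\mathbf z)|\mathbf z-\mathbf z'|,\qquad \phi_t(z,w)=1+\dist(z,\Gamma(t))^{\theta-1}+\dist(\bar w,\Gamma(t))^{\theta-1}.
\]
For each component, this follows from the bound on second derivatives when the increment is less than half the distance to the curve, and from the H\"older bound otherwise. In \eqref{belt}, the equation for $DX_t$ now gives
\[
|DX_\tau(a)-DX_\tau(a')|\le\phi\,|\Delta|,\qquad\phi(x,y)=C\int_0^T\phi_t(X_t(a))\,dt .
\]
By \eqref{gp}, $\pa_yX_t(a)=i\pa_x\g(x,0)+O(\ep)$. So for fixed $x$ and $t$, the signed distances from $z$ and $\bar w$ to $\Gamma(t)$ have $y$-derivatives bounded away from zero. Fix $1<q<2$ with $q(1-\theta)<1$. Then the integral of $\phi_t(X_t(a))^q$ over the part of $O$ in a disc of radius $R\le1$ is at most $CR^{2-q(1-\theta)}$. By Minkowski's inequality the same holds for $\phi^q$. Thus Lemma~\ref{lemuc} still applies. \qed

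\section{Non-uniqueness}\label{sec6}
In this section we prove Theorem~\ref{thmN}. Fix $k\ge0$ and set
\[
a=3k+2,\qquad m=4k+3,\qquad b=\tfrac43m,\qquad\kappa=k+1+\tfrac b2 .
\]
Constants written $C_k$ depend only on $k$.

\subsection{The self-similar profile}
Let $e_j=(\xi-i)^{-j}$, and let $0<\varrho\le\frac18$. Let $\mathcal A$ be the Banach algebra of series $F=\sum_{j\in\mathbb Z}F_j(t)e_j$, with coefficients continuous on $(0,T]$ and
\[
\|F\|_{\mathcal A}=\sum_j\varrho^{-j}\sup_t|F_j(t)|<\infty .
\]
The projection $\Pi$ keeps the terms with $j\ge1$. Let $\mathcal X$ be the space of $G=\Pi G$ with $\|G\|_{\mathcal X}=\varrho\|\pa_\xi G\|_{\mathcal A}<\infty$. For $H\in\mathcal X$, the function $Q_H=-2i\pa_\xi H^*$ is holomorphic for $|\xi+i|>\varrho$. We shall reduce the problem to
\begin{equation}\label{inner}
t\pa_tH+aH+\Pi\pa_\xi\big[(i\kappa-(k+1)\xi+Q_H)H\big]=\mathcal R,
\end{equation}
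with a small remainder $\mathcal R$. When $\mathcal R=0$, this is \eqref{model} in similarity variables.

Let $H_0=-ib\,e_2$. Then $Q_{H_0}=-4b(\xi+i)^{-3}$, and our choice of constants gives
\[
W:=i\kappa-(k+1)\xi+Q_{H_0}=a(\xi-i)+im(\xi-i)^2+O((\xi-i)^3).
\]
Hence $\Pi\pa_\xi(WH_0)=-aH_0$, and $H_0$ solves \eqref{inner} with $\mathcal R=0$. For $H=H_0+G$, equation \eqref{inner} becomes
\begin{equation}\label{eqG}
t\pa_tG-LG=\mathcal R-\Pi\pa_\xi(Q_GG),\qquad LG=-aG-\Pi\pa_\xi(WG+Q_GH_0).
\end{equation}

\begin{lemma}\label{lemlin}
Let $\varrho$ be small, depending only on $k$. Let $F=\Pi F\in\mathcal A$, and let $E=\sum_{j\ge4}E_je_j\in\mathcal X$ be independent of $t$. Then $t\pa_tG-LG=F$ has a solution $G$, real linear in $(F,E)$, such that
\[
G_j(T)=E_j\quad(j\ge4),\qquad\|G\|_{\mathcal X}\le C_k(\|F\|_{\mathcal A}+\|E\|_{\mathcal X}).
\]
\end{lemma}

\begin{proof}
Put $W_1=W-a(\xi-i)$. Then
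\[
LG=\sum_{j\ge1}a(j-2)G_je_j-\Pi\pa_\xi(W_1G)-\Pi\pa_\xi(Q_GH_0).
\]
The second term lowers the order of poles, and its norm in $\mathcal A$ is at most $C\varrho\|G\|_{\mathcal X}$, with $C$ independent of $\varrho$. The third term lies in the span of $e_2$ and $e_3$. So the modes $j\ge4$ form a closed system. Without the second term it is solved by
\[
G_j(t)=\Big(\frac tT\Big)^{a(j-2)}E_j-\int_t^T\Big(\frac t{t'}\Big)^{a(j-2)}F_j(t')\frac{dt'}{t'} .
\]
Since $a(j-2)\ge j$, this gives $j\sup|G_j|\le j|E_j|+\sup|F_j|$. For small $\varrho$, the second term is included by a Neumann series.

The modes $j\le3$ then solve a real linear system with constant coefficients in the variable $\log t$, with bounded forcing. If its matrix has no eigenvalue on the imaginary axis, we get a bounded solution by integrating the stable part from $t=0$ and the unstable part from $t=T$. We have $(LG)_1=-aG_1$. For $G=G_2e_2+G_3e_3$,
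\[
Q_G(i)=-\tfrac12\bar G_2+\tfrac{3i}8\bar G_3,\qquad\pa_\xi Q_G(i)=-\tfrac{3i}4\bar G_2-\tfrac34\bar G_3,
\]
and therefore
\[
(LG)_2=-m\bar G_2+im(G_3+\bar G_3),\qquad(LG)_3=aG_3+m\bar G_3+ib\bar G_2 .
\]
On $(\Re G_2,\Im G_3)$ and on $(\Im G_2,\Re G_3)$ the matrices are
\[
\begin{pmatrix}-m&0\\ b&a-m\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}m&2m\\ b&a+m\end{pmatrix}.
\]
The first has negative eigenvalues. The second has determinant $m(a-\frac53m)<0$, so its eigenvalues are real and nonzero.
\end{proof}

\subsection{The equation for a normal perturbation}
The solution $f^0$ is holomorphic in a strip around the real axis. By the equation, it is smooth in $t$ with values in holomorphic functions on a smaller strip. We parametrize it by particles, so that $\lambda=0$. We arrange that the particle in \eqref{order} is $\al=0$ and that $|\pa_\al f^0(0,0)|=1$. Since $f\mapsto\bar f$ preserves \eqref{muskat}, we may also assume $\pa_\al f^0_2(0,0)>0$. Let $\sigma^0$ and $V^0$ be the coefficient and the field of $f^0$. By deformation of the contour, $V^0$ continues holomorphically across the curve.

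We look for $f=f^0+ih\,\pa_\al f^0$, with $h$ real and periodic. Thus
\[
\g=\g^0+hn,\qquad\g^0=(f^0,f^{0*}),\qquad n=(i\pa_\al f^0,-i\pa_\al f^{0*}).
\]
Let $V$ be the field of the curve $f$. By Lemma~\ref{lemV}, $f$ is a solution exactly when
\begin{equation}\label{eqh}
\pa_th=\mathcal E:=F_1(\al,h)\,\pa_\al h+F_0(\al,h),
\end{equation}
where
\begin{gather*}
F_1(\al,\zeta)=\frac{[\mathcal V,n]}{J},\qquad F_0(\al,\zeta)=\frac{[\mathcal V,\pa_\al\g^0+\zeta\pa_\al n]}{J},\\
J(\al,\zeta)=[n,\pa_\al\g^0+\zeta\pa_\al n],\qquad\mathcal V=V(\g^0+\zeta n)-\pa_t\g^0-\zeta\pa_tn .
\end{gather*}
Write $V=V^0+v$. The identity \eqref{trace} for $f^0$ persists for complex $\al$, so
\begin{equation}\label{calV}
\mathcal V=i\sigma^0\pa_\al\g^0+v(\g^0+\zeta n)+O(|\zeta|).
\end{equation}
To compute $v$, differentiate \eqref{defV} along the curves $(z^\mu,w^\mu)=\g^0+\mu hn$, $0\le\mu\le1$, and integrate by parts. At points that are not crossed by these curves,
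\begin{equation}\label{eqv}
v(z,w)=\frac1{2\pi}\int_0^1\!\!\int_{-\pi}^\pi\big(-K'(w^\mu(\beta)-w),\ K'(z^\mu(\beta)-z)\big)\,h(\beta)\,J(\beta,\mu h(\beta))\,d\beta\,d\mu .
\end{equation}

\subsection{The ansatz and the estimates}
Set
\[
s(t)=\frac{\nu t^k}\kappa,\qquad\ell(t)=ts(t),\qquad\xi=\frac2\ell\tan\frac\al2,\qquad r(t)=r_0\Big(1-\frac t{2T}\Big),
\]
where $r_0$ is small depending on $f^0$. Let $\mathcal Y$ be the space of series $Y=\sum_{j\in\mathbb Z}Y_j(t)e^{ij\al}$, with continuous coefficients and
\[
\|Y\|_{\mathcal Y}=\sum_j(1+|j|)\sup_te^{|j|r(t)}|Y_j(t)|<\infty .
\]
Our ansatz is
\begin{equation}\label{ansatz}
h=\ell s\,\big(H(\xi,t)+H^*(\xi,t)+T^{1/2}Y(\al,t)\big),\qquad H=H_0+G,\qquad Y=Y^*,
\end{equation}
with $\|G\|_{\mathcal X},\|Y\|_{\mathcal Y}\le1$. This function is periodic and holomorphic in the perforated strip
\[
\mathcal D(t)=\{|\Im\al|<r(t),\ |\xi-i|>\varrho,\ |\xi+i|>\varrho\}.
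\]
On the closure of $\mathcal D(t)$ it satisfies $|h|\le C_k\ell s$ and $|\pa_\al h|\le C_ks$.

In the rest of this section, $\ep$ denotes a quantity bounded by $C_ks(T)+o(1)$. Here $o(1)$ may depend on $f^0$, and tends to $0$ with $T$ uniformly in $t,G,Y$. If $k\ge1$, then $\ep$ is small when $T$ is. If $k=0$, then $s=\nu/3$, and $\ep$ is small when $\nu$ is below an absolute constant and $T$ is small.

\begin{lemma}\label{lemest}
For small $\ep$, the function $\mathcal E$ is holomorphic in $\mathcal D(t)$, and $\mathcal E=\mathcal E^*$. Define
\[
\mathcal R=s^{-2}\Pi\mathcal E+\Pi\pa_\xi\big[(i\kappa+Q_H)H\big],\qquad\mathcal O=\frac{\mathcal E-\Pi\mathcal E-(\Pi\mathcal E)^*}{\ell s}=\sum_j\mathcal O_j(t)e^{ij\al}.
\]
Then, with $C$ independent of $T$,
\begin{equation}\label{RO}
\|\mathcal R\|_{\mathcal A}\le\ep,\qquad\sum_j\sup_te^{|j|r(t)}|\mathcal O_j(t)|\le C .
\end{equation}
On $\|G\|_{\mathcal X},\|Y\|_{\mathcal Y}\le\frac12$, the Lipschitz constants of $\mathcal R$ and $\mathcal O$ in these norms obey bounds of the same form.
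\end{lemma}

\begin{proof}
\emph{Holomorphy.} A point $\al\in\mathcal D(t)$ with $\Im\al>0$ can be joined to $\Re\al$ by a path in $\overline{\mathcal D(t)}$ of length at most $2\Im\al$. Along this path and on the nearby part of the real axis, $\pa_\al\g$ is close to $\pa_\al\g^0(\Re\al)$. As in Lemma~\ref{lemcone}, it follows that $\g(\al)\in\Omega(t)$. So $\mathcal E$ is holomorphic in the upper half of $\mathcal D(t)$ and continuous up to its boundary. By \eqref{trace} it is real on the real axis, so it extends by reflection. In particular $\mathcal O$ is holomorphic in the whole strip, and $\mathcal O_{-j}=\overline{\mathcal O_j}$.

\emph{The inner estimate.} Let $|\xi-i|\le\frac12$ and $|\zeta|\le\ell/4$. At $\al$, and at real $\beta$ with $|\beta|\le\ell^{1/2}$, we have
\[
\pa_\al\g^0=(i,-i)+O(\ep),\qquad n=(-1,-1)+O(\ep),\qquad J=2i+O(\ep).
\]
Also $\sigma^0(\al,t)=\kappa s+O(t^{k+1})=s(\kappa+o(1))$, by \eqref{order} and $|\al|\le2\ell$.

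We evaluate \eqref{eqv} at $(z,w)=\g^0(\al)+\zeta n(\al)$. By the arc-chord condition, the range $|\beta|\ge\ell^{1/2}$ contributes $O(s\ell^{1/2})$. For $|\beta|\le\ell^{1/2}$, put $\xi'=\frac2\ell\tan\frac\beta2$ and $\xi_\pm=\xi\pm i\zeta/\ell$. Then $\Im\xi_\pm\ge\frac14$, and
\[
z^\mu(\beta)-z=i\ell(\xi'-\xi_+)(1+O(\ep)),\qquad w^\mu(\beta)-w=-i\ell(\xi'-\xi_-)(1+O(\ep)).
\]
The term $Y$ contributes $O(sT^{1/2})$ to $v$. Since $H$ is holomorphic in the lower half-plane and $H^*$ in the upper one,
\[
\int_\R\frac{(H+H^*)(\xi')}{(\xi'-\xi_\pm)^2}\,d\xi'=2\pi i\,\pa_\xi H^*(\xi_\pm)=-\pi Q_H(\xi_\pm).
\]
Hence $v=is\,(Q_H(\xi_-),-Q_H(\xi_+))+O(s\ep)$. By \eqref{calV} and $|\zeta|\le ts$,
\begin{equation}\label{F01}
\frac{F_1}s=-i\kappa-\frac{Q_H(\xi_+)+Q_H(\xi_-)}2+O(\ep),\qquad\frac{F_0}s=\frac i2\big(Q_H(\xi_+)-Q_H(\xi_-)\big)+O(\ep).
\end{equation}
All terms are holomorphic in $(\xi,\zeta)$. Now let $\zeta=\ell s\eta$ with $|\eta|\le C_k$. Cauchy's estimate in $\zeta$, applied to \eqref{F01}, gives
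\[
\frac{F_1(\al,\zeta)}s=-i\kappa-Q_H(\xi)+O(\ep),\qquad\frac{F_0(\al,\zeta)-F_0(\al,0)}{s^2}=-\eta\,\pa_\xi Q_H(\xi)+O(\ep).
\]
We may take the range of $\eta$ to be twice the norm of $h/(\ell s)$ in $\mathcal A$. Expand the errors in powers of $\xi-i$ and $\eta$, and substitute $\eta=h/(\ell s)$. The errors are then $O(\ep)$ in $\mathcal A$. In $\mathcal A$ we also have $h/(\ell s)=H+H^*+o(1)$ and $\pa_\al h/s=\pa_\xi(H+H^*)+o(1)$. Therefore
\[
s^{-2}\big(\mathcal E-F_0(\al,0)\big)=-\pa_\xi\big[(i\kappa+Q_H)(H+H^*)\big]+O(\ep)\quad\text{in }\mathcal A .
\]
The functions $F_0(\al,0)$ and $(i\kappa+Q_H)H^*$ are holomorphic for $|\xi-i|\le\frac12$, so $\Pi$ annihilates them. This proves the first bound in \eqref{RO}.

\emph{The outer estimate.} Let $r_0/4\le\Im\al\le2r_0$, and let $|\zeta|$ be below a small constant. Then \eqref{eqv} gives $|v|\le C\ell s$. By \eqref{calV}, $|F_1|\le C$ and $|F_0|\le C(|\zeta|+\ell s)$. Consider the algebra of Fourier series with the norm $\sum_j\sup_te^{-jr(t)}|F_j(t)|$. Functions that are holomorphic and bounded in the above strip are bounded in this algebra. So are $Y$ and $\pa_\al Y$, and hence $h/(\ell s)$ and $\pa_\al h/(\ell s)$. Substituting as before, we find that $\mathcal E/(\ell s)$ is bounded in this algebra. In the same strip $|\xi|\ge c/\ell$, so the inner estimate gives $|\Pi\mathcal E|+|(\Pi\mathcal E)^*|\le Cs^2\ell$. This proves the second bound for $j\le0$. The terms with $j>0$ follow by symmetry.

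\emph{Lipschitz bounds.} In the two regions above, define $v$ by \eqref{eqv}. The estimates for $\mathcal E$ there did not use that $h$ is real. They remain valid when $G$, $G^*$ and $Y$ are independent complex variables in their unit balls, and the dependence on these variables is holomorphic. Cauchy's estimate gives the Lipschitz bounds.
\end{proof}

\subsection{The fixed point}
At fixed $\al$ we have $t\pa_t\xi=-(k+1)\xi$. Therefore
\[
\pa_t(\ell sH)=s^2\big(t\pa_tH+aH-(k+1)\pa_\xi(\xi H)\big),
\]
where on the right $\pa_t$ is taken at fixed $\xi$. Thus \eqref{inner}, with the remainder $\mathcal R$ of Lemma~\ref{lemest}, says that $\pa_t(\ell sH)=\Pi\mathcal E$. So \eqref{eqh} follows from \eqref{eqG} together with $\pa_t(\ell sT^{1/2}Y)=\ell s\,\mathcal O$. We solve the last equation by
\begin{equation}\label{eqY}
Y_j(t)=T^{-1/2}\int_0^t(t'/t)^{2k+1}\mathcal O_j(t')\,dt' .
\end{equation}
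We have $(1+|j|)\int_0^te^{-|j|r_0(t-t')/(2T)}dt'\le CT$. So the right side of \eqref{eqY} has norm and Lipschitz constant $O(T^{1/2})$ in $\mathcal Y$. Also $\|\Pi\pa_\xi(Q_G\hat G)\|_{\mathcal A}\le C_k\|G\|_{\mathcal X}\|\hat G\|_{\mathcal X}$.

Choose $\delta>0$ small depending on $k$, and then $\ep$ and $\|E\|_{\mathcal X}$ small compared with $\delta$. By Lemmas \ref{lemlin} and \ref{lemest}, equations \eqref{eqG} and \eqref{eqY} define a contraction of the set $\{\|G\|_{\mathcal X}\le\delta,\ \|Y\|_{\mathcal Y}\le\delta,\ Y=Y^*\}$. For $k=0$, the smallness required of $\ep$ determines $\nu_*$.

The fixed point gives a solution of \eqref{eqh} on $(0,T]$ that is analytic in $\al$ and $C^1$ in $t$. The interface at time $T$ is a normal graph over that of $f^0$, so it determines $h(\cdot,T)$. By analytic continuation it determines $H(\cdot,T)$, and hence $E$. Different $E$ therefore give different interfaces.

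On the real axis, \eqref{ansatz} and \eqref{RO} give $|\pa_\al^jh|\le Cs\ell^{1-j}$ for $j\le2$, and $|\pa_th|\le Cs^2$. This proves \eqref{size} and the Lipschitz bound. The arc-chord condition holds uniformly because $h$ and $\pa_\al h$ are small. By interpolation, the $C^\theta$ norm of $\pa_\al h$ is $O(t^{k-(k+1)\theta})$. For $k\ge1$ it follows that $f-f^0\to0$ in $C^{1,\theta}$ when $\theta<\frac k{k+1}$, and that $\pa_t(f-f^0)\to0$ uniformly. So the equation also holds at $t=0$.

Finally, $\pa_\xi H_0(0)=2b$. Hence
\[
\pa_\al f_1(0,t)=s\,\big(\kappa-4b+O(\delta+\ep)\big)<0 .
\]
Since $\pa_\al f_1$ has positive mean, $\sigma$ changes sign. This completes the proof of Theorem~\ref{thmN}. \qed

\section{Turnover points of arbitrary order}\label{sec7}
We prove Theorem~\ref{thmE}. With $\lambda=0$, equation \eqref{equ} reads
\begin{equation}\label{lag}
\pa_t\bar f(\al)=\frac1\pi\,p.v.\!\int K(f(\beta)-f(\al))\,df_1(\beta).
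\end{equation}
For any smooth initial curve, \eqref{lag} determines formal time derivatives of all orders. Let $T_j(f)$ be the resulting value of $\pa_t^j\pa_\al f_1(0,0)$, and let $\mathbf T=(T_0,\dots,T_k)$. This is a $C^1$ function of the curve in $C^N$ for large $N$. We need an analytic curve with simple turnover points and $\mathbf T=(0,\dots,0,\mu)$, $\mu>0$. It is enough to find a smooth such curve at which $D\mathbf T$ is onto. Indeed, we can then approximate the curve and $k+1$ suitable directions by analytic ones, and apply the implicit function theorem.

\emph{Two vertical lines.} For $\phi\in C_c^\infty(-1,1)$, consider first the curve $\phi(y)+iy$ oriented upwards, together with the curve $\frac\pi2+\phi(y)+iy$ oriented downwards. The marked point is $y=0$ on the first curve. For $\phi=0$ this is a steady state of \eqref{lag}. Since $\Re K(iy)=0$ and $\Re K(\pm\frac\pi2+iy)=\pm1/(2\cosh y)$, the linearized equation is
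\[
\pa_t\phi=-\frac1{2\pi\cosh y}*\pa_y\phi .
\]
Therefore
\[
DT_j(0)\phi=\frac1{2\pi}\int i\xi\Big(\frac{-i\xi}{2\cosh(\pi\xi/2)}\Big)^j\hat\phi(\xi)\,d\xi .
\]
For $j\ge1$ these functionals have linearly independent real analytic kernels, while $DT_0(0)\phi=\phi'(0)$. So $DT_0(0),\dots,DT_k(0)$ and $\phi\mapsto\phi''(0)$ are independent on $C_c^\infty(-\delta,\delta)$ for every $\delta>0$.

Choose $\phi_0$ with $D\mathbf T(0)\phi_0=(0,\dots,0,1)$ and $\phi_0''(0)=1$. Choose $\delta$ with $\phi_0''\ge\frac12$ on $[-2\delta,2\delta]$. Choose a subspace $Z\subset C_c^\infty(-\delta,\delta)$ on which $D\mathbf T(0)$ is bijective. For small $\mu>0$, the implicit function theorem gives $\phi\in\mu\phi_0+Z$ with $\phi=\mu\phi_0+O(\mu^2)$ and $\mathbf T=(0,\dots,0,\mu)$. For this $\phi$ we have $\phi''>0$ on $[-2\delta,2\delta]$, and $D\mathbf T$ is still bijective on $Z$. We fix $\mu$.

\emph{Closing the curve.} Cut the lines at heights $\pm L$. Using caps of a fixed smooth shape, join $x_1=0$ to $x_1=\frac\pi2$ at the top, and $x_1=\frac\pi2$ to $x_1=2\pi$ at the bottom. This gives a periodic interface. We claim that, as $L\to\infty$, its $\mathbf T$ converges to that of the two lines, in $C^1$ near $\phi$ in $\phi+Z$.

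Indeed, $K(z)\to\mp\frac i2$ exponentially as $\Im z\to\pm\infty$. So on compact sets the caps add to the velocity only a constant and an error $O(e^{-L})$. Each higher time derivative is a finite sum of singular integrals involving differences and derivatives of the lower ones, so the constant plays no role. Once the term containing $K$ itself is integrated by parts, all the kernels are derivatives of $K$, and these decay exponentially in the vertical distance. By induction and dominated convergence, all time derivatives are bounded in every $C^N$ uniformly in $L$, and converge on compact sets, up to the constant just mentioned. The same argument applies to their derivatives in the directions of $Z$. This proves the claim.

Fix $L$ large. By Sard's theorem, an arbitrarily small perturbation of $f_1$, supported away from the arc $|y|\le\delta$ of the first line, makes all critical points of $f_1$ non-degenerate. We may also leave the corresponding arc of the second line unchanged, since $\phi''>0$ near it. A small element of $Z$ now restores $\mathbf T=(0,\dots,0,\mu)$. It changes the curve only on these two arcs, where the second derivative stays positive. So all turnover points remain simple, and $D\mathbf T$ remains onto. \qed

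\section{Appendix}
The following lemma is a version of the similarity principle of Bers, Nirenberg and Bojarski; see \cite{AIM}.

\begin{lemma}\label{lemuc}
Let $0<\theta<1$ and $1<q<2$. There is $\ep_0>0$ with the following property. Let $\Delta$ be locally Lipschitz in a connected open set $O\subset\C$, and suppose that
\[
|\Delta_{\bar z}|\le\ep_0|\Delta_z|+\phi|\Delta|\quad\text{a.e.},\qquad\int_{O\cap B_R}\phi^q\le CR^{2-q(1-\theta)}
\]
for all discs $B_R$ of radius $R\le1$. If $\Delta$ vanishes on a nonempty open set, then $\Delta=0$. In particular this holds for bounded $\phi$.
\end{lemma}

\begin{proof}
It is enough to work in a small disc. Write $\Delta_{\bar z}=\mu\Delta_z+\psi\Delta$ with $|\mu|\le\ep_0$ and $|\psi|\le\phi$, and extend $\mu$ and $\psi$ by zero. The Beurling transform $\mathcal S$ is bounded on $L^2$, on $L^q$, and on the Morrey space defined by the condition on $\phi$ \cite{CF}. For small $\ep_0$, the operator $1-\mu\mathcal S$ is therefore inverted on all three spaces by the same Neumann series.

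Let $\chi$ be the Cauchy transform of $(1-\mu\mathcal S)^{-1}\psi$. Then $\chi_{\bar z}-\mu\chi_z=\psi$. The gradient of $\chi$ lies in the Morrey space, so $\chi$ is H\"older continuous by Morrey's lemma. Thus $F=e^{-\chi}\Delta$ is continuous, belongs to $W^{1,q}_{loc}$, and satisfies $F_{\bar z}=\mu F_z$. For a cutoff function $\eta$,
\[
(1-\mu\mathcal S)(\eta F)_{\bar z}=F(\eta_{\bar z}-\mu\eta_z)\in L^q\cap L^2 .
\]
Hence $F\in W^{1,2}_{loc}$. By the Stoilow factorization \cite[Section 5.5]{AIM}, $F$ is a holomorphic function composed with a homeomorphism. So it vanishes identically if it vanishes on an open set.
\end{proof}

\end{document}
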